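\documentclass[10pt]{amsart}
\usepackage{amssymb}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{question}{Question}
\theoremstyle{definition}
\newtheorem{prop}{Proposition}
\newtheorem{cor}[prop]{Corollary}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{fact}[prop]{Fact}
\newtheorem{defn}[prop]{Definition}
\DeclareMathOperator{\dom}{dom}
\DeclareMathOperator{\otp}{otp}
\DeclareMathOperator{\pr}{Pr}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\cf}{cf}
\newcommand{\restr}{\upharpoonright}
\newcommand{\subs}{\subseteq}
\newcommand{\T}{\mathcal{T}}
\newcommand{\topic}[1]{\medskip\noindent{\sf #1}\par\smallskip}
\numberwithin{equation}{section}

\begin{document}
\title{Strong negative partition relations with long homogeneous sets}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{successors of singular cardinals, scales, square-brackets relations, club guessing}
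\subjclass{03E02, 03E04}

\begin{abstract}
Let $\mu$ be singular. We extend Eisworth's idealized coloring theorem at $\mu^+$ from pairs to sequences of every length below $\mu^+$, with no club-guessing hypothesis. If $\cf(\mu)$ is uncountable, we obtain in ZFC a coloring of pairs with $\mu^+$ colors such that every unbounded set contains, in every color, homogeneous sets of every order type below $\mu^+$. If $\mu$ is also a strong limit, there is a graph on $\mu^+$ in which every unbounded set of vertices contains an induced copy of every graph of size $\mu$.
\end{abstract}
\maketitle

\section{Introduction}

The relation $\lambda\nrightarrow[\lambda]^2_\sigma$ says that some coloring $c:[\lambda]^2\to\sigma$ takes all of its values on every subset of $\lambda$ of full size. Throughout the paper $\mu$ is a singular cardinal, $\kappa=\cf(\mu)$, and $\lambda=\mu^+$.

A witness to this relation supplies one pair of each color inside any unbounded set. By the Erd\H{o}s--Dushnik--Miller relation $\lambda\to(\lambda,\omega+1)^2$, it also supplies a homogeneous set of order type $\omega+1$ in each color. We ask how long these homogeneous sets can be made. Order type $\lambda$ is impossible, since such a set would omit the other colors. We shall see that this is the only restriction.

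Shelah's principle $\pr_1(\tau,\tau,\sigma,\chi)$ asks for $c:[\tau]^2\to\sigma$ such that, among any $\tau$ pairwise disjoint sets in $[\tau]^{<\chi}$, each color is the constant value of $c$ on $s\times t$ for some $s<t$. Here $s<t$ means that all elements of $s$ lie below all elements of $t$. Shelah \cite{cardarith} proved $\pr_1(\lambda,\lambda,\kappa,\kappa)$. The main theorem of Eisworth's paper \cite{note} starts from a club-guessing object called an $S$-good pair $(\bar C,\bar I)$, and gives a coloring that realizes $\id_p(\bar C,\bar I)$-almost all ordinals below $\lambda$ in this way. Versions for countable cofinality, with other ideals, appear in \cite{819,apal,idealized}. Later, Eisworth \cite{more} showed that $\mu$ colors yield $\lambda$ colors, and Rinot \cite{rectangles} showed that $\lambda\nrightarrow[\lambda]^2_\sigma$ is equivalent to $\pr_1(\lambda,\lambda,\sigma,\kappa)$. The published routes to $\lambda$ colors use additional assumptions, such as a failure of stationary reflection or a scale on successors of regular cardinals; see \cite{apal,survey}. All of these theorems concern two sets $s<t$.

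Call $\T$ a \emph{block family} if it consists of $\lambda$ pairwise disjoint nonempty sets in $[\lambda]^{<\kappa}$. Our main theorem is the following.

\begin{thm}\label{main}
For every singular $\mu$ there are a proper ideal $I$ on $\lambda$, extending the nonstationary ideal, and a coloring $c:[\lambda]^2\to\lambda\times\kappa$ such that the following hold for every block family $\T$.
\begin{enumerate}
\item For $I$-almost all $\beta^*$, there are $\lambda$ many $t\in\T$ such that for all $k<\kappa$ and $\epsilon<\beta^*$, some $s\in\T$ contained in $(\epsilon,\beta^*)$ has $c[s\times t]=\{(\beta^*,k)\}$.
\item Let $X\notin I$, $k<\kappa$ and $\alpha<\lambda$. If $\alpha\geq\kappa^+$, assume that $\T$ consists of singletons. Then there are $t_\iota\in\T$ and $\beta_\iota\in X$ for $\iota<\alpha$ such that
\[
\iota<\iota'<\alpha\ \Longrightarrow\ t_\iota<\{\beta_{\iota'}\}<t_{\iota'}\text{ and }c[t_\iota\times t_{\iota'}]=\{(\beta_{\iota'},k)\}.
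\]
\end{enumerate}
If an $S$-good pair $(\bar C,\bar I)$ is given, we may take $I\subs\id_p(\bar C,\bar I)$.
\end{thm}

Clause (1) recovers the theorem of \cite{note}, and clause (2) is the extension. When $\kappa$ is uncountable, we can dispense with the ideal.

\begin{thm}\label{all}
Suppose that $\kappa>\aleph_0$, or that $\mu$ has a scale on successors of regular cardinals (as $\aleph_\omega$ does). There is $c:[\lambda]^2\to\lambda$ such that for every unbounded $A\subs\lambda$ and all $\epsilon,\alpha<\lambda$, some $H\subs A$ of order type $\alpha$ has all its pairs colored $\epsilon$.
\end{thm}

For strong limit cardinals we can prescribe the color of each pair separately, in the spirit of the embedding theorems of Erd\H{o}s and Hajnal \cite{eh}. No assumption on $2^\mu$ is needed.

\begin{thm}\label{universal}
Let $\mu$ be as in Theorem~\ref{all} and a strong limit. There is $c:[\lambda]^2\to\mu$ such that for every unbounded $A\subs\lambda$, every $\theta<\mu$ and every $P:[\mu]^2\to\theta$, there is an increasing sequence $\langle\xi_\iota:\iota<\mu\rangle$ in $A$ with
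\[
c(\xi_\iota,\xi_{\iota'})=P(\iota,\iota')\quad\text{for all }\iota<\iota'<\mu.
\]
\end{thm}

\section{Preliminaries}

We need material on club guessing, on matrices of small sets, and on scales. Fix an increasing continuous sequence of cardinals $\langle\mu_i:i<\kappa\rangle$ with limit $\mu$ and $\mu_0>\kappa$. Fix also a map $\varphi:\kappa\to\kappa\times\kappa$ that takes each value unboundedly often, and surjections $r_\xi:\mu\to\xi$ for $0<\xi<\lambda$. The relations $<^*$ and $\leq^*$ are taken modulo the bounded subsets of $\kappa$. Whenever the recipe for a coloring does not apply, its value is $0$.

\topic{Guessing clubs}

Let $S$ be a stationary set of ordinals of cofinality $\kappa$ below $\lambda$. For $\delta\in S$ let $C_\delta$ be a club of $\delta$, where $\sup_\delta|C_\delta|<\mu$. A subset of $C_\delta$ lies outside the ideal $I_\delta$ if, for all $\epsilon<\delta$ and $\rho<\mu$, it contains a nonaccumulation point of $C_\delta$ above $\epsilon$ of cofinality greater than $\rho$. A set $X$ belongs to $\id_p(\bar C,\bar I)$ if for some club $E\subs\lambda$ we have $X\cap E\cap C_\delta\in I_\delta$ for all $\delta\in S\cap E$. The pair $(\bar C,\bar I)$ is \emph{$S$-good} if this ideal is proper. By a theorem of Shelah, $S$-good pairs exist when $\kappa>\aleph_0$ \cite[Theorem 2]{819}.

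\topic{Matrices}

\begin{defn}
A \emph{matrix} is a system $D=\langle D_{\beta,i}:\beta<\lambda,\ i<\kappa\rangle$ such that
\begin{enumerate}
\item[(M1)] the sets $D_{\beta,i}$ increase with $i$, have union $\beta$, and satisfy $|D_{\beta,i}|\leq\mu_i$;
\item[(M2)] $\alpha\in D_{\beta,i}$ implies $D_{\alpha,i}\subs D_{\beta,i}$;
\item[(M3)] if $\beta$ is a successor or $\cf(\beta)\leq\mu_i$, then $D_{\beta,i}$ contains a closed cofinal subset of $\beta$.
\end{enumerate}
For $\zeta<\xi$ put $\pi_i(\zeta,\xi)=\min((D_{\xi,i}\cup\{\xi\})\setminus\zeta)$. A set $X\subs\lambda$ belongs to $I(D)$ if there is a club $E$ such that, for every $\beta$ and all large $i$, no member of $X\cap E\cap D_{\beta,i}$ has cofinality greater than $\mu_i$.
\end{defn}

Clearly $I(D)$ is an ideal containing the nonstationary sets. Any system of sets $B_{\beta,i}\subs\beta$, increasing with $i$ and of size at most $\mu_i$, can be enlarged to a matrix. First arrange (M1) and (M3), and then let $D_{\beta,i}=B_{\beta,i}\cup\bigcup\{D_{\alpha,i}:\alpha\in B_{\beta,i}\}$ by recursion on $\beta$.

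The next proof is a form of the club-guessing arguments of \cite{819,apal}.

\begin{lem}\label{proper}
There is a matrix $D$ with $\lambda\notin I(D)$. If $(\bar C,\bar I)$ is $S$-good and $C_\delta\subs D_{\delta,i}$ for all $\delta\in S$ and all large $i$, then $I(D)\subs\id_p(\bar C,\bar I)$.
\end{lem}
\begin{proof}
If $X\cap E\cap C_\delta\notin I_\delta$, then this set has members of arbitrarily large cofinality below $\mu$. This gives the second assertion.

Suppose the first assertion fails. Build increasing matrices $D^\nu$ and clubs $E_\nu$, for $\nu<\kappa^+$, so that $E_\nu$ witnesses $\lambda\in I(D^\nu)$, and $\sup(E_\nu\cap\gamma)\in D^{\nu+1}_{\gamma,0}$ whenever this supremum is below $\gamma$. For each $i$ pick $y_i\in\bigcap_\nu E_\nu$ of cofinality $\mu_i^+$. Take a successor ordinal $\beta$ above all the $y_i$, and let
\[
\gamma_i=\min\Bigl(\bigcup_{\nu<\kappa^+}D^\nu_{\beta,i}\setminus y_i\Bigr).
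\]
Then $\cf(\gamma_i)>\mu_i$ and $\gamma_i\in\bigcap_\nu E_\nu$. This is clear if $\gamma_i=y_i$. Otherwise, the failure of either property would put a point of $[y_i,\gamma_i)$ into $D^\nu_{\gamma_i,i}\subs D^\nu_{\beta,i}$ for large $\nu$. Now a single $\nu$ has $\gamma_i\in D^\nu_{\beta,i}$ for all $i$, contrary to the choice of $E_\nu$.
\end{proof}

We also use the following instance of Shelah's approachability argument.

\begin{lem}\label{chain}
Let $D$ be a matrix, $E\subs\lambda$ a club, and $\sigma\in(\kappa,\mu)$ regular. There are $i<\kappa$ and an increasing sequence $\langle\alpha_\nu:\nu<\sigma\rangle$ in $E$ with $\alpha_\nu\in D_{\alpha_{\nu'},i}$ for all $\nu<\nu'$.
\end{lem}
\begin{proof}
By Shelah's club-guessing theorem \cite{cardarith}, there is a family $\mathcal G$ of $\sigma^{++}$ subsets of $\sigma^{++}$, each of order type $\sigma$, such that every club of $\sigma^{++}$ contains one of them. Build an increasing continuous sequence $\langle\beta_\nu:\nu<\sigma^{++}\rangle$ in $E$ with this property: for $G\in\mathcal G$, if
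\[
W_{G,\nu}=\{\beta_{\nu'}:\nu'\in G,\ \nu'\leq\nu\}
\]
is contained in some $D_{\beta,i}$, then it is contained in one with $\beta<\beta_{\nu+1}$.

Applying (M3) to $\sup_\nu\beta_\nu$, we find $G$ such that $\{\beta_\nu:\nu\in G\}$ is contained in a single set of the matrix. For $\nu\in G$ let $\nu^*$ be the next element of $G$. By (M1) and (M2), $W_{G,\nu}\subs D_{\beta_{\nu^*},i}$ for some $i$. One $i$ works for $\sigma$ many $\nu$, and the corresponding ordinals $\beta_{\nu^*}$ are as required.
\end{proof}

\topic{Scales}

A \emph{scale} for $\mu$ consists of increasing regular cardinals $\langle\tau_m:m<\kappa\rangle$, above $\kappa$ and cofinal in $\mu$, and a $<^*$-increasing cofinal sequence $\langle f_\xi:\xi<\lambda\rangle$ in $\prod_m\tau_m$. Scales exist, and the restriction of a scale to an unbounded set of coordinates is a scale. The following standard results are due to Shelah \cite{cardarith}; see also \cite{am}.

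\begin{fact}\label{dichotomy}
Either some unbounded subset of $a=\{\mu_i^{++}:i<\kappa\}$ carries a scale, or $(\prod_i\mu_i^{++},<^*)$ is $\lambda^+$-directed.
\end{fact}

Indeed, if $\lambda$ has an unbounded pcf generator in $a$, then that generator carries a scale. Otherwise $J_{\leq\lambda}[a]$ consists of bounded sets, and $\prod a$ is $\lambda^+$-directed modulo this ideal.

\begin{fact}[{\cite[Theorem 2.15 and Lemma 2.19]{am}}]\label{eub}
Let $\langle g_\alpha:\alpha<\lambda\rangle$ be a $<^*$-increasing sequence of ordinal-valued functions on $\kappa$. Suppose each limit $\delta<\lambda$ has a club $e$ with $\sup_{\alpha\in e}g_\alpha<^*g_\delta$. Then the sequence has a least upper bound $g$ which is exact: every $u<^*g$ satisfies $u<^*g_\alpha$ for some $\alpha$. Moreover, for each $\rho<\mu$ we have $\cf(g(i))>\rho$ for all large $i$.
\end{fact}

Given a scale, we use a variant of Shelah's function $\Gamma$ in which the coordinates are grouped in pairs. For $\zeta<\xi<\lambda$, let
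\[
\Delta(\zeta,\xi)=\sup\{i<\kappa: f_\zeta(2i)\geq f_\xi(2i)\text{ or }f_\zeta(2i+1)\geq f_\xi(2i+1)\}<\kappa.
\]

\section{Preliminary results}

Fix a matrix and a scale. We first show that one of the functions $\pi_j$ can be controlled on an entire sequence of length $\lambda$. We then show that $\Delta$ can be controlled on sequences of any shorter length. This will allow $\Delta$ to tell the coloring which $j$ to use.

\begin{lem}\label{press}
Let $\T$ be a block family. Let $Q$ be a set of triples $(\gamma,j,t)$ with $t\in\T$, $\cf(\gamma)>\mu_j$, and $\gamma\in D_{\xi,j}$ for all $\xi\in t$. Suppose the first coordinates of these triples form a stationary set. Then there are $j$ and triples $(\gamma_\nu,j,t_\nu)\in Q$, for $\nu<\lambda$, such that
\[
\nu<\nu'\ \Longrightarrow\ t_\nu<\{\gamma_{\nu'}\}<t_{\nu'}\text{ and }\pi_j[t_\nu\times t_{\nu'}]=\{\gamma_{\nu'}\}.
\]
\end{lem}
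\begin{proof}
Choose one triple for each $\gamma$ that occurs. The set $\bigcup_{\xi\in t}D_{\xi,j}\cap\gamma$ is bounded in $\gamma$. By Fodor's lemma, its supremum and the index $j$ are constant on a stationary set. Choose the $\gamma_\nu$ in that set, each above all earlier $t_\nu$.
\end{proof}

\begin{lem}\label{cofinal}
Let $\T$ be a block family. There are $i^*<\kappa$ and, for $i\geq i^*$, ordinals $w_i<\tau_{2i}$ and unbounded sets $Y_i\subs\tau_{2i+1}$ with the following property. For all $y\in Y_i$, $\beta<\lambda$ and $u\in\prod_m\tau_m$, some $t\in\T$ above $\beta$ satisfies
\[
\sup_{\xi\in t}f_\xi(2i)=w_i,\qquad \min_{\xi\in t}f_\xi(2i+1)=y,
\]
and $f_\xi(m)>u(m)$ for all $\xi\in t$ and all $m>2i+1$.
\end{lem}
\begin{proof}
Call a subfamily of $\T$ \emph{$n$-cofinal} if for all $\beta$ and $u$ it has a member $t$ above $\beta$ with $f_\xi(m)>u(m)$ for all $\xi\in t$ and $m\geq n$.

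The family $\T$ is $2i^*$-cofinal for some $i^*$. Otherwise, choose a counterexample $(\beta_i,u_i)$ for each $i$. Every sufficiently high $t\in\T$ lies above all the $\beta_i$ and has $\sup_iu_i<^*f_\xi$ for all $\xi\in t$. As $|t|<\kappa$, this contradicts the choice of $(\beta_i,u_i)$ for large $i$.

If an $n$-cofinal family is divided into $\tau_n$ pieces, then one piece is $(n+1)$-cofinal, because $\tau_n$ counterexamples have a common bound on the coordinates above $n$. For $i\geq i^*$, divide $\T$ according to $\sup_{\xi\in t}f_\xi(2i)$ to obtain $w_i$ and a $(2i+1)$-cofinal piece. Given $\eta<\tau_{2i+1}$, the members of this piece with $\min_{\xi\in t}f_\xi(2i+1)>\eta$ still form a $(2i+1)$-cofinal family. Dividing again, we obtain a suitable $y>\eta$.
\end{proof}

With $i^*$ as above, a \emph{staging} of an ordinal $\alpha<\lambda$ is a map $\ell:\alpha\to[i^*,\kappa)$ such that $|\{\iota:\ell(\iota)\leq i\}|\leq\tau_{2i}$ for all $i$. Write $\iota\prec\iota'$ if $(\ell(\iota),\iota)$ precedes $(\ell(\iota'),\iota')$ lexicographically.

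The next lemma builds a sequence in two passes. The first pass follows the usual order of $\alpha$ and prepares many candidates for each position. The second follows $\prec$ and selects among them.

\begin{lem}\label{long}
In the setting of Lemma~\ref{cofinal}, let $a\in\prod_m\tau_m$ and let $\ell$ be a staging of $\alpha$. Assume that $\ell$ is one-to-one or that $\T$ consists of singletons. Then there are $t(\iota,y)\in\T$, for $\iota<\alpha$ and $y\in Y_{\ell(\iota)}$, with the following properties.
\begin{enumerate}
\item Let $i=\ell(\iota)$ and $\xi\in t(\iota,y)$. Then $f_\xi(2i)\leq w_i$ and $f_\xi(2i+1)\geq y$, with equality in the case of singletons. Also $f_\xi(m)>a(m)$ for $m>2i+1$, and $f_\xi(2i')>w_{i'}$ for $i'>i$.
\item Suppose that $t_\iota=t(\iota,y_\iota)$, where the $y_\iota$ satisfy
\begin{equation}\label{rising}
y_\iota>f_\zeta(2\ell(\iota)+1)\quad\text{whenever $\iota'\prec\iota$ and $\zeta\in t_{\iota'}$.}
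\end{equation}
Then $t_\iota<t_{\iota'}$ and $\Delta[t_\iota\times t_{\iota'}]=\{\max(\ell(\iota),\ell(\iota'))\}$ for all $\iota<\iota'$.
\end{enumerate}
\end{lem}
\begin{proof}
Work by recursion on $\iota$. The candidates for earlier positions number at most $\mu$, so they are bounded by some $\beta<\lambda$. Put
\[
u_\iota(m)=\sup\{f_\zeta(m):\iota'<\iota,\ 2\ell(\iota')+1<m,\ y\in Y_{\ell(\iota')},\ \zeta\in t(\iota',y)\}.
\]
Stage $i$ contributes at most $\tau_{2i+1}$ ordinals, so $u_\iota(m)<\tau_m$. For each $y\in Y_{\ell(\iota)}$, use Lemma~\ref{cofinal} to choose $t(\iota,y)$ above $\beta$, satisfying (1), and with $f_\xi(m)>u_\iota(m)$ for all its members $\xi$ and all $m>2\ell(\iota)+1$.

For (2), take $\iota<\iota'$, $\zeta\in t_\iota$ and $\xi\in t_{\iota'}$, and let $i=\max(\ell(\iota),\ell(\iota'))$. For $m>2i+1$ we have $f_\zeta(m)\leq u_{\iota'}(m)<f_\xi(m)$, so $\Delta(\zeta,\xi)\leq i$. The reverse inequality splits into three cases.
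\begin{itemize}
\item If $\ell(\iota)<\ell(\iota')$, then $f_\zeta(2i)>w_i\geq f_\xi(2i)$.
\item If $\ell(\iota)=\ell(\iota')$, then the blocks are singletons and $f_\zeta(2i)=w_i=f_\xi(2i)$.
\item If $\ell(\iota)>\ell(\iota')$, then $f_\zeta(2i+1)\geq y_\iota>f_\xi(2i+1)$.\qedhere
\end{itemize}
\end{proof}

\begin{cor}\label{signal}
Let $\T$ be a block family, $K\subs\kappa$ unbounded, and $\alpha<\lambda$. If $\alpha\geq\kappa^+$, assume that $\T$ consists of singletons. Then there is an increasing sequence $\langle t_\iota:\iota<\alpha\rangle$ in $\T$ with $\Delta[t_\iota\times t_{\iota'}]\subs K$ for all $\iota<\iota'$.
\end{cor}
\begin{proof}
Since $|\alpha|\leq\mu$, there is a staging with values in $K$. It can be taken one-to-one if $\alpha<\kappa^+$. Each $\iota$ has at most $\tau_{2\ell(\iota)}$ predecessors under $\prec$, so we can meet (\ref{rising}) by recursion along $\prec$.
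\end{proof}

\section{The main theorem}

Take a matrix $D$ from Lemma~\ref{proper}, adapted to the good pair if one is given, and take any scale. Let $I=I(D)$, and define
\[
c(\zeta,\xi)=(\pi_j(\zeta,\xi),k),\qquad\text{where }(j,k)=\varphi(\Delta(\zeta,\xi)).
\]

\begin{proof}[Proof of Theorem~\ref{main}]
We start with (2). Let $E$ be a club. Since $X\notin I$, there is $\beta$ such that, for unboundedly many $j$, some $\gamma\in X\cap E\cap D_{\beta,j}$ has cofinality greater than $\mu_j$. If $t\in\T$ lies above $\beta$ and $j$ is large, then $D_{\beta,j}\subs D_{\xi,j}$ for all $\xi\in t$. Thus Lemma~\ref{press} applies to the triples with first coordinate in $X$. It gives an index $j$ and a subfamily $\{t_\nu:\nu<\lambda\}$. Apply Corollary~\ref{signal} to this subfamily with $K=\varphi^{-1}\{(j,k)\}$.

For (1), let $G$ be the set of $\beta^*$ for which there is $j$ such that $\cf(\beta^*)>\mu_j$ and $\beta^*\in\bigcap_{\xi\in t}D_{\xi,j}$ for $\lambda$ many $t\in\T$. Given $\beta$, for all large $j$ there are $\lambda$ many $t$ with $\beta\in\bigcap_{\xi\in t}D_{\xi,j}$. By (M2), it follows that $\lambda\setminus G\in I$.

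For $\epsilon<\lambda$, $i\geq i^*$ and $y\in Y_i$, choose $s(\epsilon,i,y)\in\T$ above $\epsilon$ whose members $\zeta$ all have $f_\zeta(2i+1)\geq y$. Put
\[
v_\epsilon(m)=\sup\{f_\zeta(m):i\geq i^*,\ 2i+1<m,\ y\in Y_i,\ \zeta\in s(\epsilon,i,y)\}<\tau_m.
\]
For $I$-almost all $\beta^*$ we have $\beta^*\in G$ and $s(\epsilon,i,y)\subs\beta^*$ whenever $\epsilon<\beta^*$. Fix such a $\beta^*$, with its index $j$. There are $\lambda$ many $t$ as in the definition of $G$ that also satisfy $v_\epsilon<^*f_\xi$ for all $\epsilon<\beta^*$ and $\xi\in t$.

Given such a $t$, and given $k$ and $\epsilon$, increase $\epsilon$ so that $\pi_j$ is constantly $\beta^*$ on $(\epsilon,\beta^*)\times t$. Take a large $i$ with $\varphi(i)=(j,k)$, and take $y\in Y_i$ above $f_\xi(2i+1)$ for all $\xi\in t$. Then $\Delta$ is constantly $i$ on $s(\epsilon,i,y)\times t$, so $c$ is constantly $(\beta^*,k)$ there.
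\end{proof}

\begin{cor}
Suppose that $\sigma=\kappa$, or that $\lambda$ can be partitioned into $\sigma$ sets outside $I$. Then some coloring $[\lambda]^2\to\sigma$ has, inside every unbounded set, homogeneous sets of every color and every order type below $\lambda$.
\end{cor}
\begin{proof}
Use the second coordinate of $c$, or compose the first coordinate with the partition.
\end{proof}

\section{From $\cf(\mu)$ to $\mu^+$}

To prove Theorem~\ref{all}, it is enough to find a coloring $c_0$ with the required property for $\mu$ colors. We can then put $c(\zeta,\xi)=r_\xi(c_0(\zeta,\xi))$ and, given $A$ and $\epsilon$, pass to an unbounded subset of $A$ on which $r_\xi(z)=\epsilon$ for a fixed $z$. By Fact~\ref{dichotomy}, we need only treat the following two cases.

\topic{Case 1: there is a scale on successors of regular cardinals}

Here we lift colorings along the scale, following an idea of Shelah and Todor\v{c}evi\'c.

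\begin{defn}
A coloring $d:[\tau]^2\to\sigma$ is \emph{$\chi$-extending} if for every unbounded $Y\subs\tau$ and every $z<\sigma$ there is $b<\tau$ such that, for each $s\in[\tau\setminus b]^{<\chi}$, unboundedly many $y\in Y$ have $d[s\times\{y\}]\subs\{z\}$. We call $b$ an \emph{anchor} for $(Y,z)$.
\end{defn}

Any ordinal above an anchor is again an anchor. Suppose $\tau$ is regular, $\chi<\tau$ is infinite, and $(Y,z)$ has no anchor. Adding one large point to each counterexample, we get an increasing sequence $\langle s_\nu:\nu<\tau\rangle$ in $[\tau]^{<\chi}$ such that
\begin{equation}\label{noanchor}
d[s_\nu\times\{y\}]\neq\{z\}\quad\text{for all $\nu$ and all $y\in Y$ above $s_\nu$.}
\end{equation}
In particular, a witness to $\pr_1(\tau,\tau,\sigma,\chi)$ is $\chi$-extending: thin out the $s_\nu$ and attach a point of $Y$ to each.

Rinot \cite{complicated} proved $\pr_1(\tau,\tau,\tau,\chi)$ when $\tau$ is the successor of a regular cardinal, $\chi$ is regular, and $\chi^+<\tau$. After thinning the scale so that $\tau_m^{++}<\tau_{m+1}$, we therefore have $\tau_{2i}^+$-extending colorings $d_i:[\tau_{2i+1}]^2\to\tau_{2i+1}$.

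\begin{proof}[Proof of Theorem~\ref{all} in Case 1]
Let
\[
c_0(\zeta,\xi)=d_i(\{f_\zeta(2i+1),f_\xi(2i+1)\}),\qquad\text{where }i=\Delta(\zeta,\xi).
\]
Given $A$, $\alpha$ and $z<\mu$, apply Lemma~\ref{cofinal} to the singletons from $A$, with $i^*$ so large that $z<\tau_{2i^*}$. Apply Lemma~\ref{long} to any staging of $\alpha$, taking $a(2i+1)$ to be an anchor for $(Y_i,z)$. Write $t_\iota=\{\xi_\iota\}$.

We choose $y_\iota\in Y_i\setminus a(2i+1)$, where $i=\ell(\iota)$, by recursion along $\prec$. The set $s=\{f_{\xi_{\iota'}}(2i+1):\iota'\prec\iota\}$ has size at most $\tau_{2i}$ and is disjoint from $a(2i+1)$. So we can take $y_\iota$ above $s$ with $d_i[s\times\{y_\iota\}]\subs\{z\}$. By Lemma~\ref{long}, every pair from the resulting sequence has color $z$.
\end{proof}

\topic{Case 2: $\kappa>\aleph_0$ and $\prod_i\mu_i^{++}$ is $\lambda^+$-directed}

Fix an $S$-good pair, and a matrix with $C_\delta\subs D_{\delta,i}$ for all large $i$. There is a club $E^*$ such that every club $E$ contains $E^*\cap C_\delta$ for some $\delta$ with $E^*\cap C_\delta\notin I_\delta$. Otherwise we could shrink a club $\theta^+$ times, where $\theta=\sup_\delta|C_\delta|$. A point $\delta$ guessing the intersection would then give a strictly decreasing $\theta^+$-sequence of subsets of $C_\delta$.

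Let $S^*=\{\delta\in S:E^*\cap C_\delta\notin I_\delta\}$. For $\delta\in S^*$, choose an increasing sequence $\langle\gamma^\delta_i:i<\kappa\rangle$ in $E^*\cap C_\delta$, cofinal in $\delta$, with $\cf(\gamma_i^\delta)>\mu_i$. Say that $\delta$ \emph{guesses} $E$ if all the $\gamma^\delta_i$ lie in $E$. Call $T\subs S^*$ \emph{large} if every club is guessed by a member of $T$. Then $S^*$ is large, and the sets that are not large form a $\lambda$-complete ideal containing the bounded sets.

Ulam's argument splits $S^*$ into many large sets. The point of the next proposition is that the piece containing $\delta$ can be recognized from $\gamma^\delta_i$ and an arbitrary ordinal above $\delta$.

\begin{prop}\label{labels}
For every $\sigma<\mu$ there are $F_i:[\lambda]^2\to\sigma$ for $i<\kappa$, and large sets $T_z$ for $z<\sigma$, such that
\[
\delta\in T_z\text{ and }\delta\leq\beta<\lambda\ \Longrightarrow\ F_i(\gamma^\delta_i,\beta)=z\text{ for unboundedly many }i.
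\]
\end{prop}
\begin{proof}
\emph{Step 1: bounded traces.} This step follows Shelah's construction of better scales. By directedness, choose $g_\delta\in\prod_i\mu_i^{++}$ by recursion on $\delta<\lambda$ so that, for every $\beta<\lambda$,
\[
\sup\{g_\alpha(i):\alpha\in D_{\beta,i}\cap\delta\}<g_\delta(i)\quad\text{for all large }i.
\]
By (M1) and (M3), Fact~\ref{eub} gives an exact upper bound $g$. By directedness again, $g(i)<\mu_i^{++}$ for large $i$. Fodor's lemma and Fact~\ref{eub} show that $\{i:\cf(g(i))<\mu_i\}$ is nonstationary. Since $\mu_i$ is singular for limit $i$, there is a club $C\subs\kappa$ of limit ordinals on which $\cf(g(i))=\mu_i^+$. For the rest of the proof $i$ ranges over $C$.

Fix a cofinal $R_i\subs g(i)$ of order type $\mu_i^+$. Let $h_\alpha(i)=\otp(R_i\cap g_\alpha(i))$ if $g_\alpha(i)<g(i)$, and $h_\alpha(i)=0$ otherwise. By exactness, every function in $\prod_{i\in C}\mu_i^+$ is $<^*h_\alpha$ for all large $\alpha$. Define
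\[
\Phi_i(\gamma,\beta)=\sup\{h_\alpha(i):\alpha\in D_{\beta,i}\cap\gamma\}<\mu_i^+,\qquad p_{\delta,\beta}(i)=\Phi_i(\gamma^\delta_i,\beta).
\]
The choice of $g_\delta$ gives $p_{\delta,\beta}\leq^*h_\delta$, and (M2) gives
\begin{equation}\label{monotone}
\beta\in D_{\beta',i}\ \Longrightarrow\ p_{\delta,\beta}(i)\leq p_{\delta,\beta'}(i).
\end{equation}
Finally, for each $x<\mu_i^+$ write $x+1=\bigcup_{j<i}Z_j(i,x)$ with $|Z_j(i,x)|\leq\mu_j$. Put $Z_j(i,x)=\emptyset$ for $j\geq i$.

\smallskip
\emph{Step 2: stabilization.} We claim that for each $\delta\in S^*$ there is $\beta_\delta\geq\delta$ such that
\[
X_{\delta,\beta}=\{i:p_{\delta,\beta}(i)=p_{\delta,\beta_\delta}(i)\}
\]
is stationary for every $\beta\geq\beta_\delta$.

Suppose not, and omit the subscript $\delta$ from $p$. Then each $\beta\geq\delta$ has a $\beta'>\beta$ with $p_\beta<p_{\beta'}$ on a club. By Fodor's lemma, each $\beta$ also has a $j$ such that $p_\beta(i)\in Z_j(i,h_\delta(i))$ for stationarily many $i$. One $j$ works for an unbounded set $B$ of ordinals $\beta\geq\delta$.

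Apply Lemma~\ref{chain} to the club of limit points of $B$ that are closed under $\beta\mapsto\beta'$. We get a chain $\langle\alpha_\nu:\nu<\mu_j^+\rangle$ with some index $i_0$. For each $\nu$ pick $\beta_\nu\in B\cap(\alpha_\nu,\alpha_{\nu+1})$. By (\ref{monotone}) there is $i\geq i_0$ with $p_{\beta_\nu}(i)\in Z_j(i,h_\delta(i))$ and
\[
p_{\alpha_\nu}(i)\leq p_{\beta_\nu}(i)<p_{\beta'_\nu}(i)\leq p_{\alpha_{\nu+1}}(i).
\]
The same $i$ serves for $\mu_j^+$ many $\nu$. Since $p_{\alpha_\nu}(i)$ is nondecreasing in $\nu$, we obtain $\mu_j^+$ distinct elements of $Z_j(i,h_\delta(i))$. This contradiction proves the claim.

Write $p_\delta=p_{\delta,\beta_\delta}$. Call a subset of $\kappa$ \emph{$\delta$-positive} if it meets every $X_{\delta,\beta}$ in a stationary set. By (\ref{monotone}), the sets $X_{\delta,\beta}$ decrease modulo bounded sets. Since $\cf(\lambda)>\kappa$, Fodor's lemma implies that a regressive function on a $\delta$-positive set is constant on a $\delta$-positive set.

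\smallskip
\emph{Step 3: splitting.} If $\eta<\delta$, then $h_\eta\leq^*p_\delta$. Hence there is $j$ such that
\begin{equation}\label{ulam}
\{i:h_\eta(i)\in Z_j(i,p_\delta(i))\}\text{ is $\delta$-positive.}
\end{equation}
For each $\eta$, some $j$ works for a large set $U_\eta$ of ordinals $\delta$. Fix a $j$ that arises in this way for unboundedly many $\eta$. We may assume that $\sigma$ is regular and greater than $\mu_j$.

Among these $\eta$ choose $\eta_\nu$, for $\nu<\sigma$, with $\sup_{\nu'<\nu}h_{\eta_{\nu'}}<^*h_{\eta_\nu}$. After passing to a subsequence, there is $i_0$ such that $\nu\mapsto h_{\eta_\nu}(i)$ is one-to-one for every $i\geq i_0$. For these $i$ and for $x<\mu_i^+$, put
\[
q_i(x)=\sup\{\nu<\sigma:h_{\eta_\nu}(i)\in Z_j(i,x)\}<\sigma.
\]

If $\delta\in U_{\eta_\nu}$, then $q_i(p_\delta(i))\geq\nu$ on a $\delta$-positive set, by (\ref{ulam}). Also $\sup_iq_i(p_\delta(i))<\sigma$. By $\lambda$-completeness, there are $\nu'<\sigma$ and a large set of $\delta$ for which $q_i(p_\delta(i))\in[\nu,\nu')$ on a $\delta$-positive set. We can therefore choose pairwise disjoint intervals $N_z\subs\sigma$ and large sets $T_z$, for $z<\sigma$, such that
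\[
\delta\in T_z\ \Longrightarrow\ \{i:q_i(p_\delta(i))\in N_z\}\text{ is $\delta$-positive.}
\]

For each $\beta$ fix $\hat\beta<\lambda$ above $\beta_\delta$ for all $\delta\leq\beta$ in $S^*$. Set $F_i(\gamma,\beta)=z$ when $q_i(\Phi_i(\gamma,\hat\beta))\in N_z$. If $\delta\in T_z$ and $\beta\geq\delta$, the last displayed set meets $X_{\delta,\hat\beta}$ in a stationary set. Every $i$ in the intersection has $F_i(\gamma_i^\delta,\beta)=z$.
\end{proof}

Fix any scale. For $l<\kappa$, let $F^l_i$ and $T^l_z$ be given by Proposition~\ref{labels} with $\sigma=\tau_l$.

\begin{proof}[Proof of Theorem~\ref{all} in Case 2]
Let
\[
c_0(\zeta,\xi)=F^l_j(\pi_j(\zeta,\xi),\xi),\qquad\text{where }(j,l)=\varphi(\Delta(\zeta,\xi)).
\]
Fix an unbounded $A$ and $z<\tau_l$. Given a club $E$, take $\delta\in T^l_z$ guessing $E$, and take $\xi\in A$ above $\delta$. There is $j$ with $\gamma^\delta_j\in D_{\xi,j}$ and $F^l_j(\gamma^\delta_j,\xi)=z$. Lemma~\ref{press} now gives an index $j$ and an unbounded $A'\subs A$ such that $F^l_j(\pi_j(\zeta,\xi),\xi)=z$ for all $\zeta<\xi$ in $A'$. Apply Corollary~\ref{signal} to the singletons from $A'$, with $K=\varphi^{-1}\{(j,l)\}$.
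\end{proof}

\section{On arbitrary patterns}

We prove Theorem~\ref{universal} using the same two cases. The \emph{$\iota$th column} of a pattern $P$ is the sequence $\langle P(\iota',\iota):\iota'<\iota\rangle$. In each case, the coloring recovers the position of the smaller ordinal and the column of the larger one.

\begin{proof}[Proof of Theorem~\ref{universal} in Case 1]
Write $\theta_i=\tau_{2i}$. Since $\mu$ is a strong limit, we may assume the scale was thinned so that $2^{\theta_i}<\tau_{2i+1}$. An \emph{$i$-code} is a triple $(b,N,\rho)$, where
\begin{itemize}
\item $b<\tau_{2i+1}$,
\item $N$ is a partial function from $\prod_{m<2i}\tau_m$ to $\theta_i$ of size at most $\theta_i$, and
\item $\rho\in{}^{<\theta_i}\theta_i$.
\end{itemize}
For each $b$ there are at most $2^{\theta_i}$ codes, so we can number the $i$-codes by the ordinals below $\tau_{2i+1}$.

Given $\zeta<\xi$, let $i=\Delta(\zeta,\xi)$ and $x=f_\zeta(2i+1)$. Let $(b,N,\rho)$ be the code numbered by $d_i(x,f_\xi(2i+1))$, and put
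\[
c(\zeta,\xi)=\begin{cases}\rho(d_i(b,x))&\text{if }f_\zeta(2i)=f_\xi(2i),\\ \rho(N(f_\zeta\restr 2i))&\text{otherwise.}\end{cases}
\]

Let $A$ and $P:[\mu]^2\to\theta$ be given. Apply Lemma~\ref{cofinal} to the singletons from $A$, with $\theta\leq\theta_{i^*}$. For $\iota<\mu$, let $\ell(\iota)$ be the least $i\geq i^*$ with $\iota<\theta_i$. Thus $\prec$ is the usual order. Let $b_i$ be an anchor for $(Y_i,\iota)$ for all $\iota<\theta_i$, so that each set
\[
Y_{i,\iota}=\{y\in Y_i:y>b_i\text{ and }d_i(b_i,y)=\iota\}
\]
is unbounded. Let $a(2i+1)$ be a common anchor for these sets and the numbers of all codes beginning with $b_i$. Apply Lemma~\ref{long}, and write $t_\iota=\{\xi_\iota\}$.

We choose $y_\iota\in Y_{i,\iota}\setminus a(2i+1)$, where $i=\ell(\iota)$, by recursion. By (\ref{rising}), the restrictions $f_{\xi_{\iota'}}\restr 2i$ for $\ell(\iota')<i$ are distinct. Let $N$ send each of them to its index $\iota'$, and let $\rho$ be the $\iota$th column of $P$. By the choice of $a(2i+1)$, we can take $y_\iota$ satisfying (\ref{rising}) so that $d_i(f_{\xi_{\iota'}}(2i+1),y_\iota)$ numbers $(b_i,N,\rho)$ for every $\iota'<\iota$.

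Now let $\iota'<\iota$. By Lemma~\ref{long}, $\Delta(\xi_{\iota'},\xi_\iota)=i$, and the first clause in the definition of $c$ applies exactly when $\ell(\iota')=i$. Either clause gives $c(\xi_{\iota'},\xi_\iota)=\rho(\iota')=P(\iota',\iota)$.
\end{proof}

For Case 2 we combine Proposition~\ref{labels} with Todor\v{c}evi\'c's minimal walks \cite{minimal}.

\begin{lem}\label{extending}
In Case 2 there is a $\mu$-extending coloring $d:[\lambda]^2\to\mu$.
\end{lem}
\begin{proof}
By \cite[Section 3]{note}, there is a $C$-sequence $\langle e_\beta:\beta<\lambda\rangle$ such that $|e_\beta|<\mu$, and $C_\delta\subs e_\beta$ whenever $\delta\in e_\beta\cap S$. The walk to $\zeta$ steps from $\beta$ to $\min(e_\beta\setminus\zeta)$. We use three standard properties.
\begin{enumerate}
\item[(W1)] If the walk from $\xi$ to $\zeta$ visits $\beta$, then it is the walk from $\xi$ to $\beta$ followed by the walk from $\beta$ to $\zeta$.
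\item[(W2)] If $\delta<\xi$ is a limit, then some $\beta'$ with $\delta\in e_{\beta'}$ lies on the walk from $\xi$ to $\zeta$ for all large $\zeta<\delta$.
\item[(W3)] If $\gamma<\xi$ is a limit, then some $\beta'$ with $\sup(e_{\beta'}\cap\gamma)=\gamma$ lies on the walk from $\xi$ to $\zeta$ for all large $\zeta<\gamma$.
\end{enumerate}

Define $L(\zeta,\xi)\in\prod_m\tau_m$ by letting $L(\zeta,\xi)(m)$ be the supremum of $F^m_i(\gamma,\beta)$ over all $i<\kappa$ and all steps from $\beta$ to $\gamma$ in the walk from $\xi$ to $\zeta$. Passing to a subsequence of the scale, assume that $L(\zeta,\xi)<^*f_\xi$ for all $\zeta<\xi$. Put
\[
\Delta^*(\zeta,\xi)=\sup\{m:L(\zeta,\xi)(m)\geq f_\xi(m)\},
\]
and let $d(\zeta,\xi)=F^l_j(\pi_j(\zeta,\xi),\xi)$, where $(j,l)=\varphi(\Delta^*(\zeta,\xi))$.

Let $\mathcal S$ be a family of $\lambda$ pairwise disjoint nonempty sets of size less than $\mu$, and let $z^*<\tau_l$. In view of (\ref{noanchor}), it suffices to show that every large $\xi$ has some $s\in\mathcal S$ below it with $d[s\times\{\xi\}]=\{z^*\}$. We may assume that all members of $\mathcal S$ have size at most some $\theta<\mu$.

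Let $E_0$ be the club of limit ordinals each of whose final segments contains a member of $\mathcal S$. For $\epsilon<\lambda$, choose $\bar\epsilon<\lambda$ so that for all $m$ and $z<\tau_m$, some $\delta\in T^m_z\cap(\epsilon,\bar\epsilon)$ guesses $E_0$. We claim that for each $\beta\geq\bar\epsilon$ there is $s(\epsilon,\beta,m,z)\in\mathcal S$, contained in $(\epsilon,\bar\epsilon)$, with
\[
L(\zeta,\beta)(m)\geq z\quad\text{for all }\zeta\in s(\epsilon,\beta,m,z).
\]
To see this, take such a $\delta$ and apply (W2) to $\delta<\beta$, obtaining $\beta'$. Choose a large $i$ with $F^m_i(\gamma^\delta_i,\beta')=z$. Then $\gamma^\delta_i\in e_{\beta'}$ and $\cf(\gamma^\delta_i)>|e_{\beta'}|$. So for all large $\zeta<\gamma_i^\delta$, the walk from $\beta$ to $\zeta$ steps from $\beta'$ to $\gamma^\delta_i$. Since $\gamma^\delta_i\in E_0$, the claim follows.

For $n$ with $\tau_n>\theta$, put
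\[
u_{\epsilon,\beta}(n)=\sup\{L(\zeta,\beta)(n):m<n,\ z<\tau_m,\ \zeta\in s(\epsilon,\beta,m,z)\}<\tau_n.
\]
Let $E$ be the club of limit ordinals each of whose final segments contains $\mu$ pairwise disjoint intervals $[\epsilon,\bar\epsilon]$. Take $\delta\in T^l_{z^*}$ guessing $E$. Let $\xi>\delta$ be so large that $u_{\epsilon,\beta}<^*f_\xi$ whenever $\bar\epsilon\leq\beta<\delta$.

Choose $j$ such that $\gamma=\gamma^\delta_j$ lies in $D_{\xi,j}$ and $F^l_j(\gamma,\xi)=z^*$. Take $\beta'$ from (W3). For all $\zeta$ in some final segment of $\gamma$, we have $\pi_j(\zeta,\xi)=\gamma$ and the walk from $\xi$ to $\zeta$ visits $\beta'$. As $|e_{\beta'}|<\mu$, this final segment contains an interval $[\epsilon,\bar\epsilon]$ disjoint from $e_{\beta'}$. Let $\beta=\min(e_{\beta'}\setminus\epsilon)$, so $\bar\epsilon<\beta<\gamma$. By (W1), for $\zeta$ in the interval, $L(\zeta,\xi)$ is the pointwise maximum of $L(\zeta,\beta)$ and $L(\beta,\xi)$.

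Choose $m$ with $\varphi(m)=(j,l)$ and $\tau_m>\theta$, beyond which $f_\xi$ exceeds both $u_{\epsilon,\beta}$ and $L(\beta,\xi)$. Every $\zeta\in s(\epsilon,\beta,m,f_\xi(m))$ then has $\Delta^*(\zeta,\xi)=m$, and hence $d(\zeta,\xi)=z^*$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{universal} in Case 2]
Since $\mu$ is a strong limit, we can enumerate $\bigcup_{\theta<\mu}{}^{<\mu}\theta$ as $\langle\rho_z:z<\mu\rangle$. With $d$ as in Lemma~\ref{extending}, put
\[
c(\zeta,\xi)=\rho_{d(b,\xi)}\bigl(\dom\rho_{d(b,\zeta)}\bigr),\qquad\text{where }b=r_\xi(d(\zeta,\xi)).
\]

Given $A$ and $P$, let $b$ be an anchor for $(A,z)$ for all $z<\mu$. For each $\iota<\mu$ we can then find an unbounded $A_\iota\subs A\setminus(b+1)$ and $v_\iota<\mu$ such that, for all $\xi\in A_\iota$, the sequence $\rho_{d(b,\xi)}$ is the $\iota$th column of $P$ and $r_\xi(v_\iota)=b$. Above a common anchor for the pairs $(A_\iota,v_\iota)$, recursively choose increasing $\xi_\iota\in A_\iota$ with $d(\xi_{\iota'},\xi_\iota)=v_\iota$ for all $\iota'<\iota$. The column with index $\iota'$ has domain $\iota'$, so $c(\xi_{\iota'},\xi_\iota)=P(\iota',\iota)$.
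\end{proof}

\section{Final Comments}

Neither the number of colors nor the range of order types in Theorem~\ref{all} can be increased, and the patterns in Theorem~\ref{universal} cannot have more than $\mu$ vertices. The results have three limitations. First, Lemma~\ref{long} separates positions of the same stage by an equality of scale values. This is why sequences of length at least $\kappa^+$ are restricted to singletons.

\begin{question}
If $\kappa>\aleph_0$, does Theorem~\ref{all} hold for arbitrary block families?
\end{question}

Second, we realize nonconstant patterns only in order types up to $\mu$.

\begin{question}
Does Theorem~\ref{universal} hold for patterns $P:[\alpha]^2\to\theta$ with $\mu<\alpha<\lambda$?
\end{question}

Third, for countable cofinality we obtain more than countably many colors only from a suitable scale or from a partition into $I$-positive sets.

\begin{question}
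If $\kappa=\aleph_0$, does $\lambda\nrightarrow[\lambda]^2_\lambda$ imply the conclusion of Theorem~\ref{all}?
\end{question}

\begin{thebibliography}{99}

\bibitem{am} U.~Abraham and M.~Magidor. Cardinal arithmetic. In {\em Handbook of Set Theory}, pages 1149--1227. Springer, 2010.

\bibitem{note} T.~Eisworth. A note on strong negative partition relations. {\em Fund. Math.}, 202:97--123, 2009. arXiv:math/0703647.

\bibitem{apal} T.~Eisworth. Club-guessing, stationary reflection, and coloring theorems. {\em Ann. Pure Appl. Logic}, 161:1216--1243, 2010.

\bibitem{more} T.~Eisworth. Getting more colors I, II. {\em J. Symbolic Logic}, 78, 2013.

\bibitem{idealized} T.~Eisworth. On idealized versions of $\pr_1(\mu^+,\mu^+,\mu^+,\cf(\mu))$. {\em Arch. Math. Logic}, 53:809--824, 2014.

\bibitem{819} T.~Eisworth and S.~Shelah. Successors of singular cardinals and coloring theorems II. {\em J. Symbolic Logic}, 74:1287--1309, 2009.

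\bibitem{eh} P.~Erd\H{o}s and A.~Hajnal. Embedding theorems for graphs establishing negative partition relations. {\em Period. Math. Hungar.}, 9:205--230, 1978.

\bibitem{rectangles} A.~Rinot. Transforming rectangles into squares, with applications to strong colorings. {\em Adv. Math.}, 231:1085--1099, 2012.

\bibitem{complicated} A.~Rinot. Complicated colorings. {\em Math. Res. Lett.}, 21:1367--1388, 2014.

\bibitem{survey} A.~Rinot. May the successor of a singular cardinal be J\'onsson? arXiv:2312.08253.

\bibitem{cardarith} S.~Shelah. {\em Cardinal Arithmetic}, volume 29 of {\em Oxford Logic Guides}. Oxford University Press, 1994.

\bibitem{minimal} S.~Todor\v{c}evi\'c. Partitioning pairs of countable ordinals. {\em Acta Math.}, 159:261--294, 1987.

\end{thebibliography}
\end{document}
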